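\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sr}{sr}
\newcommand{\THR}{\mathsf{THR}}
\newcommand{\MAJ}{\mathsf{MAJ}}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}

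\title{Weights at the Bottom Matter as Much as They Can}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chattopadhyay and Mande separated the depth-2 threshold circuit classes $\THR\circ\MAJ$ and $\THR\circ\THR$ by a function on $n$ bits of sign rank $2^{\Omega(n^{1/4})}$. Every function has a $\THR\circ\MAJ$ circuit of size $2^{O(n)}$, so the strongest conceivable separation is $2^{\Omega(n)}$.

We prove this separation. There is a function that is computed by a $\THR\circ\THR$ circuit with $n^{1+o(1)}$ gates and has sign rank $2^{\Omega(n)}$. We also show that the largest sign rank of a $\THR\circ\THR$ circuit is $2^{\Theta(s)}$ for $s$ gates and $2^{\Theta(\sqrt w)}$ for $w$ wires.

The proof derives sign rank lower bounds from randomness extractors that tolerate quantum side information. Its main ingredient is such an extractor with almost linearly many seeds and linear output length, in which every seed selects a single modular linear form.
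\end{abstract}

\section{Introduction}

A threshold gate outputs the sign of an affine function of its inputs. We write $\THR$ for such gates with arbitrary weights, and $\MAJ$ for those with polynomially bounded integer weights. A basic question about depth-2 circuits is how much is gained by allowing large weights in either layer. Goldmann, H{\aa}stad and Razborov \cite{GHR92} showed that large weights in the bottom layer gain nothing below a $\MAJ$ gate, and that large weights in the top gate do help. Chattopadhyay and Mande \cite{CM17,CM22} settled the remaining comparison. For polynomial size, the resulting picture is
\[
\MAJ\circ\MAJ=\MAJ\circ\THR\subsetneq\THR\circ\MAJ\subsetneq\THR\circ\THR .
\]

The last separation goes through \emph{sign rank}. Split the input of a $\pm1$-valued function $F$ into two parts $x,y$. Then $\sr(F)$ is the least rank of a real matrix whose $(x,y)$ entry has sign $F(x,y)$. Small $\THR\circ\MAJ$ circuits have small sign rank \cite{FKLMSS01}. Chattopadhyay and Mande proved that a decision list of Equalities on $n$ bits, which has a linear size $\THR\circ\THR$ circuit, has sign rank $2^{\Omega(n^{1/4})}$. To our knowledge this has remained the best bound for any function in $\THR\circ\THR$. Bun and Juvekar \cite{BJ26} recently obtained $2^{\Omega(\sqrt n)}$ for the conjunction of two $\THR\circ\MAJ$ circuits, but that is a circuit of depth three.

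These results leave open the possibility that the bottom weights can always be made small at a subexponential cost. We show that they cannot. The \emph{size} of a circuit means its number of gates.

\begin{theorem}\label{thm:main}
For every large $n$ there is a function $F_n$ on $n$ bits that is computed by a $\THR\circ\THR$ circuit of size $n^{1+o(1)}$ and has sign rank $2^{\Omega(n)}$. Consequently, $\THR\circ\MAJ$ circuits for $F_n$ have size $2^{\Omega(n)}$. This holds even if the bottom gates may use integer weights up to $2^{cn}$, for an absolute constant $c>0$.
\end{theorem}

Both bounds are optimal up to the constant in the exponent, because a DNF is a $\THR\circ\MAJ$ circuit. By the theorem of Paturi and Simon \cite{PS86}, the unbounded-error communication complexity of $F_n$ is $\Theta(n)$.

The circuit of \cite{CM17} has only linearly many wires. A simpler instance of our construction gives the optimal sign rank under that restriction too.

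\begin{theorem}\label{thm:wires}
For every large $n$ there is a function on $n$ bits that is computed by a $\THR\circ\THR$ circuit with $O(\sqrt n)$ gates and $O(n)$ wires and has sign rank $2^{\Omega(\sqrt n)}$.
\end{theorem}

\begin{corollary}\label{cor:tight}
The largest sign rank of a $\THR\circ\THR$ circuit with $s$ gates is $2^{\Theta(s)}$, and with $w$ wires it is $2^{\Theta(\sqrt w)}$. Moreover, some $\THR\circ\THR$ circuits of size $O(n)$ on $n$ bits need $\THR\circ\MAJ$ size $2^{n^{1-o(1)}}$.
\end{corollary}

Unlike the function of \cite{CM17}, our functions are not given by decision lists, and some of their weights are chosen by the probabilistic method.

\subsection{Our Techniques and Related Work}

The lower bound of \cite{CM17} follows Razborov and Sherstov \cite{RS10} in using approximation theory to produce a smooth hard distribution. We work directly with Forster's normalization \cite{For02}, which turns a sign representation of rank $r$ into one with entries in $[-1,1]$ and mean square $1/r$. Our functions have the form
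\begin{equation}\label{eq:F}
F(a,x;\,b,y)=\sgn\Big(L(a,b)-m\,\theta(x,y)+\tfrac12\Big),\qquad L(a,b)=\sum_{j=1}^t w_ja_jb_j .
\end{equation}
Here $m$ is exponentially large, and $\theta$ is an integer combination of tests that compare a hash of $x$ with a hash of $y$.

A Fourier estimate shows that a normalized representation has almost the same average at consecutive values of $L$. It must therefore be tiny where $L=m\theta$, since the sign changes there. This step is close to the discrepancy bounds of \cite{GHR92}, Sherstov \cite{She21}, and Hatami, Hosseini and Lovett \cite{HHL22}. In particular, weights with small Fourier coefficients modulo $m$ are central in \cite{She21}. Smoothness of an averaged representation also drives the proof in \cite{BJ26}.

The new step is to choose $\theta$ so that a matrix of low rank cannot be tiny on a relevant level set of $\theta$ unless it is tiny on average. We regard the vector attached to a row $x$ as $\log r$ qubits of information about $x$. If the hash functions form an extractor against such information, then inside a typical hash bucket these vectors have nearly the same second moments as they have overall. Hence the entries on which two hashes agree carry their share of the squared mass. Taking the hashes to be disjoint blocks of the input, analysed as in Nayak's bound for random access codes \cite{Nay99}, already gives Theorem~\ref{thm:wires}.

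Theorem~\ref{thm:main} needs about $n$ hash functions, each with $\Omega(n)$ output bits, on only $O(n)$ input bits. Quantum-proof extractors with short seeds are known \cite{DPVR12,BT12,CW26}, and that of Ben-Aroya and Ta-Shma \cite{BT12} has logarithmic seed length and linear output length. However, our bottom gates must be able to compare two hashes, so we need every hash to be one linear form modulo an integer. We know of no earlier construction of this kind with these parameters.

We arrange the input in rows. Grolmusz's set system \cite{Gro00} selects rows that say little about each other. Each row is cut into concentric spheres, and the convexity idea of Behrend \cite{Beh46} shows that a typical bit is nearly unbiased given the rest of its ball. We then shift the radii in different rows by nearly pairwise independent amounts. This produces layers that all behave like their average, so a constant error is paid once rather than once per layer. Finally, each layer is hashed with a small-bias set \cite{AR94}; see \cite{FS08} for an earlier use of such sets against quantum information. Section~\ref{sec:ext} builds the extractor. Section~\ref{sec:lb} uses only its statement and can be read first.

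\section{Preliminaries}

Inputs are in $\zo$, logarithms are to base two, $[M]=\{1,\dots,M\}$, and $\ee(\xi)=e^{2\pi i\xi}$. Unspecified distributions are uniform. The top gate of a depth-2 circuit reads only bottom gates. An \emph{exact threshold} is a condition $\sum_j w_jx_j=c$ with integer coefficients. Its indicator is the difference of two $0/1$-valued threshold gates, so a threshold of $s$ exact thresholds is a $\THR\circ\THR$ circuit with $2s$ bottom gates \cite{HP10}.

\begin{theorem}[Forster \cite{For02}]\label{thm:forster}
If $\sr(F)=r$, then there are unit vectors $u_x,v_y\in\R^r$ with $F(x,y)\ip{u_x}{v_y}>0$ for all $x,y$ and $\E_x u_xu_x^T=I/r$.
\end{theorem}

\begin{lemma}[Forster et al.~\cite{FKLMSS01}]\label{lem:fklmss}
A threshold of $s$ threshold gates on $n$ bits, whose bottom weights are integers of magnitude at most $W$, has sign rank $O(snW)$.
\end{lemma}

The next observation supplies the upper bounds in Corollary~\ref{cor:tight}. It combines the exponential representations of \cite{HP15} with the clearing of denominators in \cite{BRS95}.

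\begin{lemma}\label{lem:upper}
Suppose a $\THR\circ\THR$ circuit has $s$ bottom gates, at most $s'$ of which have fan-in greater than $f$. Then its sign rank is at most $(s+1)2^{f+s'}$.
\end{lemma}
\begin{proof}
Write the circuit as $\sgn(c_0+\sum_i c_i\one[\alpha_i(x)>\beta_i(y)])$, with no ties at any gate. Replace each gate of fan-in greater than $f$ by $e^{\lambda\alpha_i(x)}/(e^{\lambda\alpha_i(x)}+e^{\lambda\beta_i(y)})$. For large $\lambda$ no sign changes. Now multiply by all the denominators. Each of the $s+1$ terms becomes an entrywise product of one matrix of rank at most $2^f$ and at most $s'$ matrices of rank at most two.
\end{proof}

For real matrices, $\|A\|$ is the spectral norm and $\|A\|_p$ is the Schatten $p$-norm. Thus $\|A\|_1$ is the trace norm and $\|A\|_2$ is the Frobenius norm. We put $\ip AB=\tr A^TB$ and $|A|=(A^TA)^{1/2}$. A \emph{contraction} is a matrix with $\|A\|\le1$.

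\begin{lemma}\label{lem:matrix}
Let $A,B$ have the same number of columns, and put $\phi=\big\||A|\,|B|\big\|_1$. Then
\[
\tfrac12\big(\|A\|_2^2+\|B\|_2^2-\|A^TA-B^TB\|_1\big)\ \le\ \phi\ \le\ \big(\|A\|_2\,\|B\|_2\,\ip{|A|}{|B|}\big)^{1/2}.
\]
Also $\ip A{VB}\le\phi$ for every contraction $V$. If $A,B$ have the same number of rows, equality holds for some orthogonal $V$.
\end{lemma}
\begin{proof}
The lower bound follows from $\phi\ge\ip{|A|}{|B|}$ and the Powers--St{\o}rmer inequality $\big\||A|-|B|\big\|_2^2\le\|A^TA-B^TB\|_1$ \cite{PS70}. The upper bound is H\"older's inequality with exponents $4,2,4$, applied to $|A|^{1/2}\cdot(|A|^{1/2}|B|^{1/2})\cdot|B|^{1/2}$. Finally, $\ip A{VB}=\tr(VBA^T)$ and $\|BA^T\|_1=\phi$ by polar decomposition, so the last claims are the duality of the trace and spectral norms.
\end{proof}

\begin{definition}[Sources]
A \emph{source} on a finite set assigns to each element $x$ a real positive semidefinite $r\times r$ matrix $\rho(x)$, with $\sum_x\tr\rho(x)=1$. The dimension $r$ is arbitrary. For a function $Y$ of $x$, let
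\[
\rho(Y=y)=\sum_{x:Y(x)=y}\rho(x),\qquad H(Y)=-\sum_y\tr\big(\rho(Y=y)\log\rho(Y=y)\big).
\]
If $Y$ has codomain $\mathcal Y$ and $Z$ is another function of $x$, the \emph{deficiency} and the \emph{error} of $Y$ given $Z$ are
\begin{align*}
D(Y\mid Z)&=\log|\mathcal Y|-H(Y,Z)+H(Z),\\
\err(Y\mid Z)&=\sum_{y,z}\big\|\rho(Y=y,Z=z)-\rho(Z=z)/|\mathcal Y|\big\|_1 .
\end{align*}
We write $D(Y)$ and $\err(Y)$ when $Z$ is constant.
\end{definition}

A source is a classical-quantum state, and $H(Y)$ is the entropy of $Y$ together with the quantum part. For constant $Z$, the term $H(Z)$ is the entropy of $\sum_x\rho(x)$, which is at most $\log r$. We use the following standard facts; see \cite[Chapter 5]{Wat18}.

\begin{lemma}\label{lem:facts}
\begin{enumerate}
\item[(a)] $D(Y\mid Z)\ge0$ and $D(Y,Y'\mid Z)=D(Y\mid Z)+D(Y'\mid Y,Z)$.
\item[(b)] If $Z$ is a function of $Z'$, then $D(Y\mid Z)\le D(Y\mid Z')$ (strong subadditivity). Hence $\sum_iD(Y_i\mid Z)\le D(Y_1,Y_2,\ldots\mid Z)$.
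\item[(c)] $\err(Y\mid Z)\le\sqrt{2D(Y\mid Z)}$ (Pinsker's inequality), and $\err(Y\mid Z)\le2$.
\item[(d)] If $Y$ is a function of $Z$, then $\err(Y,Y')\le\err(Y)+\err(Y'\mid Z)$.
\end{enumerate}
\end{lemma}

Part (d) is just the triangle inequality. Like the definition of $\err$, it does not need the traces to sum to one.

\begin{definition}[Linear forms and extractors]
A \emph{linear form modulo $q$} is a map $h:\zo^N\to\Z_q$ given by $h(x)=\sum_jw_jx_j\bmod q$ with $w_j\in\{0,\dots,q-1\}$. Its \emph{load} is $\sum_jw_j/q$. A list $h_0,\dots,h_{S-1}$ of linear forms with a common modulus is a \emph{$(\Delta,\epsilon)$-extractor} if $\E_i\err(h_i)\le\epsilon$ for every source on $\zo^N$ with $D(x)\le\Delta$.
\end{definition}

The load measures the cost in gates: a condition $h(x)=h(y)+\beta$ is a disjoint union of at most $2\load(h)+1$ exact thresholds.

\begin{remark}\label{rem:cond}
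Extractors also work conditionally. If $X$ takes values in $\zo^N$ and $D(X\mid Z)\le\Delta$, then $\E_i\err(h_i(X)\mid Z)\le\epsilon$. To see this, apply the definition to the source $x\mapsto\bigoplus_z\rho(X=x,Z=z)$.
\end{remark}

Let $h,h'$ be linear forms modulo $q,q'$, with coefficients $w_j,w'_j$, on disjoint sets of coordinates $C,C'$. Their \emph{stack} is the linear form
\[
h\star h'=\sum_{j\in C}w_jx_j+q\sum_{j\in C'}w'_jx_j \bmod qq'.
\]
Its load is $\load(h)/q'+\load(h')$.

\begin{lemma}\label{lem:stack}
$\err(h\star h')\le\err(h)+\err(h'\mid x_C)$, whether or not the traces sum to one.
\end{lemma}
\begin{proof}
Division by $q$ with remainder identifies $h\star h'$ with the pair $(h,h'+c)\in\Z_q\times\Z_{q'}$, where the carry $c$ depends only on $x_C$. Since $\err(h'+c\mid x_C)=\err(h'\mid x_C)$, Lemma~\ref{lem:facts}(d) applies.
\end{proof}

\begin{theorem}[Grolmusz \cite{Gro00}]\label{thm:grolmusz}
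There is $c>0$ such that for every large $k$ there are at least $\exp(c\log^2k/\log\log k)$ vectors $v_l\in\Z_6^k$ with $\ip{v_l}{v_{l'}}=0$ if and only if $l=l'$.
\end{theorem}

\section{Extracting randomness with linear forms}\label{sec:ext}

This section proves the following theorem.

\begin{theorem}\label{thm:ext}
For every $\epsilon\in(0,1)$ there is $\gamma>0$ such that, for every large power of two $n$, there is a $(\gamma n,\epsilon)$-extractor on $12n$ bits with modulus at least $2^{\gamma n}$. It consists of $S$ forms, where $n\le S\le n^{1+o(1)}$, and each has load $O(\log n)$.
\end{theorem}

We first build an extractor on $6n$ bits and ignore the load. Put $M=2^{\lceil(\log\log n)^{3/2}\rceil}$, and write $n=KM^d$ with $d$ an integer and $M^{22}\le K<M^{23}$. Further, put
\[
k=\lceil\sqrt{\log n}\,\rceil,\qquad G=M^3,\qquad \ell=\frac n{2G},\qquad R=4\log M,\qquad J=2^{12R}=M^{48}.
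\]
For large $n$ we have $d^3\le M$, and each of $M$, $d^d$ and $6^k$ is $n^{o(1)}$. Since $\log K=O((\log\log n)^{3/2})$, Theorem~\ref{thm:grolmusz} provides vectors $v_1,\dots,v_{6K}\in\Z_6^k$.

Index the $6n$ coordinates by pairs $(l,z)\in[6K]\times[M]^d$, and call $l$ the \emph{row} of $(l,z)$. A seed has four independent, uniformly chosen parts.

\begin{enumerate}
\item \textbf{Rows.} A vector $s\in\Z_6^k$ divides the rows into at most six classes, according to the value of $\ip s{v_l}$. Fix a set $T_s$ of exactly $K$ rows inside a largest class.

\item \textbf{Centre.} A point $a\in[dM]^d$ defines $f_a(z)=\sum_i(z_i-a_i)^2$. On $[M]^d$ its values lie in $\{0,\dots,G-1\}$.

\item \textbf{Shifts.} Identify $T_s$ with the field $\F_K$, and fix a map $\pi:\F_K\to\{0,\dots,2G-1\}$ with fibres of equal size. A pair $\alpha,\beta\in\F_K$ with $\alpha\ne0$ defines shifts $\tau_l=\pi(\alpha l+\beta)$ and disjoint \emph{layers}
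\[
\Lambda_b=\{(l,z):l\in T_s,\ f_a(z)+\tau_l=G+b\},\qquad 0\le b<G .
\]
Every $z$ occurs in $\Lambda_b$ with exactly $K/(2G)$ rows, so $|\Lambda_b|=\ell$.

\item \textbf{Hash.} Fix a prime $p$ with $2^{\ell/2^{15}}\le p\le2\cdot2^{\ell/2^{15}}$. Then $p>J$ for large $n$. Fix $w_1,\dots,w_\ell\in\Z_p^2$ such that
\begin{equation}\label{eq:bias}
\big|\E_j\chi(w_j)\big|\le2^{-6}\quad\text{for every nontrivial character $\chi$ of $\Z_p^2$.}
\end{equation}
By Hoeffding's inequality, a random choice fails with probability at most $4p^2\exp(-\ell/2^{14})<1$. For a set $\Lambda$ of $\ell$ coordinates, identified with $[\ell]$ in lexicographic order, put $Y^\Lambda=\sum_{j\in\Lambda}w_jx_j\in\Z_p^2$. A number $u\in[J]$ defines the form $g^\Lambda_u=Y^\Lambda_1+uY^\Lambda_2$ modulo $p$.
\end{enumerate}

The form selected by the seed is
\begin{equation}\label{eq:h}
h=g_u^{\Lambda_0}\star g_u^{\Lambda_1}\star\cdots\star g_u^{\Lambda_{G-1}}.
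\end{equation}
Its modulus is $p^G\ge2^{n/2^{16}}$. The number of seeds is $6^k(dM)^dK(K-1)J$, which lies between $n$ and $n^{1+o(1)}$.

\subsection{Most bits are nearly unbiased}

Given $s$, $a$ and a coordinate $j=(l,z)$ with $l\in T_s$, let $C_j$ consist of all coordinates in the rows $T_s\setminus\{l\}$, together with those $(l,z')$ for which $z'\ne z$ and $f_a(z')\le f_a(z)$. This set does not depend on the shifts. Yet for every choice of shifts,
\begin{equation}\label{eq:contain}
j\in\Lambda_b\quad\Longrightarrow\quad(\Lambda_0\cup\dots\cup\Lambda_b)\setminus\{j\}\subseteq C_j .
\end{equation}

\begin{lemma}\label{lem:bits}
For a source with $D(x)\le\Delta$, put $\kappa(s,a)=\frac1n\sum_{j\in T_s\times[M]^d}\err(x_j\mid x_{C_j})$. Then $\E_{s,a}\kappa(s,a)\le6\sqrt{\Delta/n}$.
\end{lemma}
\begin{proof}
Write $X_l$ for the bits in row $l$, and $X_T$ for those in a set $T$ of rows. For $l\in T_s$ let $\Delta_{s,l}=D(X_l\mid X_{T_s\setminus\{l\}})$. Let $T(s,l)$ be the class of $l$ under $s$. A row $l'$ that lies in both $T(s,l)$ and $T(s+v_l,l)$ satisfies $\ip{v_l}{v_{l'}}=0$, and so equals $l$. Thus for $l\in T_s$ the set $T_s\setminus\{l\}$ lies in the complement of $T(s+v_l,l)$. By Lemma~\ref{lem:facts}(a,b) and the uniformity of $s+v_l$,
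\begin{equation}\label{eq:rows}
\E_s\sum_{l\in T_s}\Delta_{s,l}\le\sum_{l=1}^{6K}\E_sD\big(X_l\mid X_{\overline{T(s+v_l,l)}}\big)=\E_s\sum_{l=1}^{6K}D\big(X_l\mid X_{\overline{T(s,l)}}\big)\le6\Delta .
\end{equation}
The last step holds because each class $T$ contributes at most $D(X_T\mid X_{\overline T})\le\Delta$.

Now fix $s$ and $l\in T_s$. For $\omega\in\Z^d$, order $[M]^d$ by increasing $\ip\omega z$, breaking ties in a fixed way. Let $\delta_\omega(z)$ be the deficiency of $x_{l,z}$ given $X_{T_s\setminus\{l\}}$ and the bits of row $l$ that precede $z$. The chain rule gives $\sum_z\delta_\omega(z)=\Delta_{s,l}$. For $\omega=z-a$ we have
\[
f_a(z')-f_a(z)=2\ip\omega{z'-z}+\|z'-z\|^2 .
\]
So every $z'\neq z$ with $f_a(z')\le f_a(z)$ precedes $z$ in this order, and $D(x_{l,z}\mid x_{C_{l,z}})\le\delta_{z-a}(z)$. The vector $z-a$ takes at most $(dM+M)^d\le3(dM)^d$ values, whence
\[
\E_a\sum_zD(x_{l,z}\mid x_{C_{l,z}})\le\frac1{(dM)^d}\sum_\omega\sum_z\delta_\omega(z)\le3\Delta_{s,l}.
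\]
By \eqref{eq:rows}, the average of $D(x_j\mid x_{C_j})$ over $s,a,j$ is at most $18\Delta/n$. Lemma~\ref{lem:facts}(c) and concavity finish the proof.
\end{proof}

We next express this as an approximate symmetry. A \emph{tall matrix} $\Psi$ has $r$ columns and consists of one $r\times r$ block $\Psi_x$ for each $x\in\zo^{6n}$, placed one below another. We write $\err_\Psi$ for errors computed with $\rho(x)=\Psi_x^T\Psi_x$. For $j\notin C$, a \emph{flip of $j$ fixing $C$} is a symmetric orthogonal matrix, acting on tall matrices from the left, whose $(x,x')$ block vanishes unless $x_j\ne x'_j$ and $x_C=x'_C$. The next lemma is a form of Uhlmann's theorem.

\begin{lemma}\label{lem:flip}
If $\|\Psi\|_2=1$ and $j\notin C$, then some flip $U$ of $j$ fixing $C$ satisfies $\ip\Psi{U\Psi}\ge1-\err_\Psi(x_j\mid x_C)$.
\end{lemma}
\begin{proof}
For each value $c$ of $x_C$, let $A_c$ and $B_c$ collect the blocks of $\Psi$ with $x_C=c$ and with $x_j=0$ and $x_j=1$, respectively. By Lemma~\ref{lem:matrix}, there is an orthogonal $V_c$ with
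\[
2\ip{A_c}{V_cB_c}\ge\|A_c\|_2^2+\|B_c\|_2^2-\|A_c^TA_c-B_c^TB_c\|_1 .
\]
Take $U=\bigoplus_c\left(\begin{smallmatrix}0&V_c\\V_c^T&0\end{smallmatrix}\right)$ and sum over $c$. The trace norms add up to $\err_\Psi(x_j\mid x_C)$.
\end{proof}

\subsection{Hashing one layer}

The hash of a layer is very close to uniform if $\Psi$ can be obtained from a matrix of moderate norm by repeatedly averaging over flips in that layer. The flips need not commute.

\begin{lemma}\label{lem:layer}
Let $\Lambda,C$ be disjoint sets of coordinates with $|\Lambda|=\ell$. For $j\in\Lambda$ let $U_j$ be a flip of $j$ fixing $(C\cup\Lambda)\setminus\{j\}$, and put $O=\frac1\ell\sum_{j\in\Lambda}U_j$. For all tall matrices $\Psi,\Phi$ with $\|\Psi\|_2\le1$,
\[
\E_{u\in[J]}\err_\Psi(g^\Lambda_u\mid x_C)\le2\|\Psi-O^R\Phi\|_2+3\cdot4^{-R}\|\Phi\|_2 .
\]
\end{lemma}
\begin{proof}
For a tall matrix $\Theta$, let $\Theta_{c,y}$ collect the blocks with $x_C=c$ and $Y^\Lambda=y$. If there are none, we set $|\Theta_{c,y}|=0$. Put $\rho(x)=\Psi_x^T\Psi_x$.

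We first write the error as an inner product. For each $u$, $c$ and $v\in\Z_p$, take a symmetric contraction that attains the corresponding trace norm in $\err_\Psi(g_u^\Lambda\mid x_C)$. Subtract its average over $v$ and divide by two. This gives symmetric $r\times r$ contractions $P^u_{c,v}$ with $\sum_vP^u_{c,v}=0$ and
\[
\err_\Psi(g_u^\Lambda\mid x_C)=2\sum_{c,v}\tr\big(P^u_{c,v}\,\rho(x_C=c,\ g^\Lambda_u=v)\big).
\]
Put $P_{c,y}=\E_uP^u_{c,\,y_1+uy_2}$, and define a tall matrix $\Xi$ by $\Xi_{c,y}=\Psi_{c,y}P_{c,y}$. Then $\|\Xi\|_2\le1$ and
\begin{equation}\label{eq:test}
\E_u\err_\Psi(g_u^\Lambda\mid x_C)=2\ip\Xi\Psi\le2\|\Psi-O^R\Phi\|_2+2\ip\Xi{O^R\Phi}.
\end{equation}

For uniform $y\in\Z_p^2$, the $J$ values $y_1+uy_2$ are uniform and pairwise independent. So the cross terms in $\E_yP_{c,y}^2$ vanish, and $\|\E_yP_{c,y}^2\|\le1/J$. By polar decomposition, $|\Xi_{c,y}|=Z_{c,y}\Psi_{c,y}P_{c,y}$ for some contraction $Z_{c,y}$. Thus $\sum_y|\Xi_{c,y}|$ is the product of the block row $(Z_{c,y}\Psi_{c,y})_y$ and the block column $(P_{c,y})_y$. The latter has squared spectral norm at most $p^2/J$. Therefore
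\begin{equation}\label{eq:mean}
\frac1{p^2}\sum_c\Big\|\sum_y|\Xi_{c,y}|\Big\|_2^2\le\frac1J\sum_{c,y}\|\Psi_{c,y}\|_2^2\le\frac1J .
\end{equation}

Write $U_j=U_j^++U_j^-$, where the contraction $U_j^+$ changes $x_j$ from $0$ to $1$ and the contraction $U_j^-$ changes it from $1$ to $0$. Then
\[
O^R=\sum_{\sigma\in\{+,-\}^R}\ \E_{j_1,\dots,j_R\in\Lambda}U_{j_1}^{\sigma_1}\cdots U_{j_R}^{\sigma_R}.
\]
Fix $\sigma$. The product $V=U_{j_1}^{\sigma_1}\cdots U_{j_R}^{\sigma_R}$ is a contraction that maps the part indexed by $(c,y)$ into the part indexed by $(c,y+w)$, where $w=\sum_i\sigma_iw_{j_i}$. Applying Lemma~\ref{lem:matrix} to each part, and then the Cauchy--Schwarz inequality, gives
\[
\ip\Xi{V\Phi}\le\Big(\|\Xi\|_2\,\|\Phi\|_2\sum_{c,y}\big\langle|\Xi_{c,y+w}|,|\Phi_{c,y}|\big\rangle\Big)^{1/2}.
\]
By \eqref{eq:bias}, $|\E\chi(w)|\le2^{-6R}$ for nontrivial $\chi$, where the expectation is over $j_1,\dots,j_R$. Expand the sum above in characters of $y$. Using \eqref{eq:mean} for the trivial character and Parseval's identity for the others, we get
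\[
\E_w\sum_{c,y}\big\langle|\Xi_{c,y+w}|,|\Phi_{c,y}|\big\rangle\le\big(J^{-1/2}+2^{-6R}\big)\|\Phi\|_2=2\cdot2^{-6R}\|\Phi\|_2 .
\]
By concavity, $\E\ip\Xi{V\Phi}\le\sqrt2\cdot2^{-3R}\|\Phi\|_2$. Sum over the $2^R$ choices of $\sigma$ and substitute in \eqref{eq:test}.
\end{proof}

\subsection{Combining the layers}

\begin{lemma}\label{lem:all}
For every source with $D(x)\le\Delta$, the forms \eqref{eq:h} satisfy $\E\err(h)\le14(\Delta/n)^{1/4}+15/M$.
\end{lemma}
\begin{proof}
Let $\Psi_x=\rho(x)^{1/2}$, so that $\|\Psi\|_2=1$. Fix $s,a$ and write $\kappa=\kappa(s,a)$. For each $j\in T_s\times[M]^d$, let $U_j$ be the flip of $j$ fixing $C_j$ given by Lemma~\ref{lem:flip}. Their average $\bar O$ is a symmetric contraction with $\ip\Psi{(I-\bar O)\Psi}\le\kappa$.

Let $\Psi'$ be the projection of $\Psi$ onto the eigenspaces of $\bar O$ with eigenvalue at least $1/2$. Put $\Phi=\bar O^{-R}\Psi'$, with the inverse taken on those eigenspaces. Then
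\begin{equation}\label{eq:trunc}
\|\Psi'\|_2\le1,\qquad\|\Psi-\Psi'\|_2^2\le2\kappa,\qquad\|\bar O^i\Phi\|_2\le2^{R-i}\quad(0\le i\le R).
\end{equation}
None of these matrices depends on the shifts.

Let $O_b=\frac1\ell\sum_{j\in\Lambda_b}U_j$. Grouping the terms by row,
\[
O_b=\frac1K\sum_{l\in T_s}V_l(\tau_l),\qquad V_l(\tau)=\frac{2G}{M^d}\sum_{z:\,f_a(z)=G+b-\tau}U_{l,z}.
\]
Here $\|V_l(\tau)\|\le2G$, and the average of $V_l(\tau)$ over $\tau\in\{0,\dots,2G-1\}$ is $\E_zU_{l,z}$. If $\alpha=0$ were allowed, the $\tau_l$ would be uniform and pairwise independent. For a fixed tall matrix $\Theta$ this would give $\E\|(O_b-\bar O)\Theta\|_2^2\le(4G^2/K)\|\Theta\|_2^2$. Excluding $\alpha=0$ at most doubles this expectation, so
\[
\E_{\alpha,\beta}\|(O_b-\bar O)\Theta\|_2\le\frac{3G}{\sqrt K}\|\Theta\|_2\le3M^{-8}\|\Theta\|_2 .
\]
We have $\|O_b\|\le1$ and $O_b^R-\bar O^R=\sum_{i=0}^{R-1}O_b^{R-1-i}(O_b-\bar O)\bar O^i$. Taking $\Theta=\bar O^i\Phi$, and using \eqref{eq:trunc} and $2^R=M^4$, we obtain
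\[
\E_{\alpha,\beta}\|O_b^R\Phi-\Psi'\|_2\le3M^{-8}\cdot2^{R+1}=6M^{-4}.
\]
By \eqref{eq:contain}, Lemma~\ref{lem:layer} applies with $\Lambda=\Lambda_b$ and $C=\Lambda_0\cup\dots\cup\Lambda_{b-1}$. It gives
\[
\E_{\alpha,\beta,u}\err_{\Psi'}\big(g_u^{\Lambda_b}\mid x_C\big)\le12M^{-4}+3\cdot2^{-R}=15M^{-4}.
\]
Summing over the $G=M^3$ layers with Lemma~\ref{lem:stack} yields $\E_{\alpha,\beta,u}\err_{\Psi'}(h)\le15/M$.

It remains to return to $\Psi$. We have
\[
\sum_x\|\Psi_x^T\Psi_x-\Psi_x'^T\Psi'_x\|_1\le\sum_x\big(\|\Psi_x\|_2+\|\Psi'_x\|_2\big)\|\Psi_x-\Psi'_x\|_2\le2\sqrt{2\kappa},
\]
so $\err_\Psi(h)\le\err_{\Psi'}(h)+4\sqrt{2\kappa}$. By Lemma~\ref{lem:bits} and concavity, the average of $4\sqrt{2\kappa}$ over $s,a$ is at most $4\sqrt{12}\,(\Delta/n)^{1/4}\le14(\Delta/n)^{1/4}$.
\end{proof}

The forms \eqref{eq:h} may have large load. We reduce it by stacking a short form on top of each.

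\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Put $\epsilon_0=\epsilon/8$ and $\gamma_0=(\epsilon_0/28)^4$. By Lemma~\ref{lem:all}, for every large power of two $n$ the forms \eqref{eq:h} are a $(\gamma_0n,\epsilon_0)$-extractor $\mathcal H_n$ on $6n$ bits. Let $n'$ be the least power of two with $n'\ge2^{16}\log n$. The modulus $q'$ of $\mathcal H_{n'}$ is at least $n$.

Take two strings $x,x'$ of $6n$ bits each, and cut $x'$ into $n/n'$ blocks $x'_i$ of $6n'$ bits. Let $\mathcal H'$ list every form of $\mathcal H_{n'}$ applied to every block. It has $n^{1+o(1)}$ members.

Suppose $D(x,x')\le\epsilon_0\gamma_0n$. Then the forms of $\mathcal H_n$, applied to $x$, have average error at most $\epsilon_0$. Also $\sum_iD(x'_i\mid x)\le\epsilon_0\gamma_0n$, so all but an $\epsilon_0$ fraction of the blocks have $D(x'_i\mid x)\le\gamma_0n'$. By Remark~\ref{rem:cond}, the average of $\err(h'\mid x)$ over $h'\in\mathcal H'$ is at most $3\epsilon_0$.

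Repeat the shorter of the lists $\mathcal H_n,\mathcal H'$ cyclically until they have equal length. This at most doubles its average error. By Lemma~\ref{lem:stack}, the stacks $h_i\star h'_i$ have average error at most $8\epsilon_0=\epsilon$. Their modulus is at least $2^{n/2^{16}}$, and their load is at most $6n/q'+6n'=O(\log n)$. Take $\gamma=\min\{\epsilon_0\gamma_0,2^{-16}\}$.
\end{proof}

\section{Lower bounds}\label{sec:lb}

We now specify $L$ and $\theta$ in \eqref{eq:F}. Call a matrix $A$ \emph{bounded} if $A(a,b)=\ip{u_a}{v_b}$ for real vectors of norm at most one, in any dimension.

\begin{lemma}\label{lem:L}
Let $t$ be large and $m=2^{\lfloor t/200\rfloor}$. There are $w_1,\dots,w_t\in\{0,\dots,m-1\}$ such that $L(a,b)=\sum_jw_ja_jb_j$ has the following properties. For every bounded $A$ on $\zo^t\times\zo^t$ and every integer $c$,
\begin{align}
\big|\E\big[A\cdot(\one[L=c]-\one[L=c-1])\big]\big|&\le9/m^2,\label{eq:smooth}\\
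\big|\E\big[A\cdot\one[m\text{ divides }L]\big]-\tfrac1m\E A\big|&\le1/m^2.\label{eq:equi}
\end{align}
\end{lemma}
\begin{proof}
Choose the $w_j$ independently and uniformly. For $\xi\in[1/m,1/2]$, the expectation of $\cos(2\pi\xi w_j)$ is at most $1/(2m\xi)\le1/2$. Since $50m\,e^{-t/128}<1$, Hoeffding's inequality gives a choice with $\frac1t\sum_j\cos(2\pi\xi w_j)\le5/8$ at every multiple $\xi$ of $1/(100m)$ in this interval. This average is $2\pi m$-Lipschitz in $\xi$, even, and of period one. So it is at most $3/4$ whenever $\xi$ has distance at least $1/m$ from $\Z$.

The matrix $2^{-t}[\ee(\xi L(a,b))]_{a,b}$ is the tensor product of the matrices $\frac12\left(\begin{smallmatrix}1&1\\1&\ee(\xi w_j)\end{smallmatrix}\right)$. The $j$th factor has squared spectral norm
\[
\tfrac12\big(1+|\cos\pi\xi w_j|\big)\le1-\tfrac18\big(1-\cos2\pi\xi w_j\big).
\]
Hence, for $\xi$ at distance at least $1/m$ from $\Z$, the product has norm at most $e^{-t/64}\le m^{-2}$. Put $\widehat A(\xi)=\E[A\,\ee(\xi L)]$. Applying the norm bound to each coordinate of the vectors $u_a,v_b$, and then Cauchy--Schwarz, gives $|\widehat A(\xi)|\le m^{-2}$ for these $\xi$. For all $\xi$ we have $|\widehat A(\xi)|\le1$.

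By Fourier inversion, the left side of \eqref{eq:smooth} is at most
\[
\int_{-1/2}^{1/2}|\widehat A(\xi)|\,|1-\ee(\xi)|\,d\xi\le\int_{-1/m}^{1/m}2\pi|\xi|\,d\xi+\frac2{m^2}\le\frac9{m^2}.
\]
Inequality \eqref{eq:equi} follows from $\E[A\cdot\one[m\text{ divides }L]]=\frac1m\sum_{i=0}^{m-1}\widehat A(i/m)$.
\end{proof}

Next, fix a $(\Delta,1/8)$-extractor $h_0,\dots,h_{S-1}$ on $N$ bits with modulus $q$. For offsets $\beta_i\in\Z_q$, define tests on $\zo^N\times\zo^N$ by
\[
E_i(x',y')=\one[h_i(x')=h_i(y')+\beta_i].
\]
With random offsets, on any fixed input these tests pass independently, each with probability $1/q$. By Markov's inequality we can therefore fix the offsets so that, on a uniform input,
\begin{equation}\label{eq:overlap}
\Pr\Big[\sum_iE_i\ge1\Big]\le\frac{3S}q,\qquad\Pr\Big[\sum_iE_i\ge2\Big]\le\frac{3S^2}{2q^2}.
\end{equation}
For $x=(x^1,x^2)$ and $y=(y^1,y^2)$ in $\zo^{2N}$, put
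\[
\theta(x,y)=\sum_{i=0}^{S-1}i\,E_i(x^1,y^1)-\sum_{i=0}^{S-1}i\,E_i(x^2,y^2).
\]
Using two copies lets the same $2S$ tests produce each value $k\le S/2$ in many ways. Let $\nu_k(x,y)=q^2$ if exactly one test passes on $(x^1,y^1)$, exactly one passes on $(x^2,y^2)$, and $\theta(x,y)=k$. Otherwise let $\nu_k(x,y)=0$. By \eqref{eq:overlap}, $\E\nu_k\le9S^2$.

The following lemma says that a matrix of low rank cannot avoid the support of $\nu_k$.

\begin{lemma}\label{lem:hit}
Let $W(x,y)$ have rank at most $r$ and entries in $[-1,1]$. For every integer $0\le k\le S/2$,
\[
\E[\nu_kW^2]\ge\frac{\E W^2}{4r}-\zeta,\qquad\text{where }\zeta=r2^{-\Delta}+\frac{9S^3}q .
\]
\end{lemma}
\begin{proof}
Put $\eta=\E W^2$. We may assume $\eta\ge r^22^{-\Delta}$, since otherwise the right side is negative. Take a singular value decomposition $W(x,y)=\sum_j\sigma_jf_j(x)g_j(y)$ with at most $r$ terms, where the $f_j$, and likewise the $g_j$, are orthonormal under the uniform distribution. Then $\sum_j\sigma_j^2=\eta$, so $\sigma=\sum_j\sigma_j$ satisfies $\sigma^2\ge\eta$. Put
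\[
u_x=\big(\sqrt{\sigma_j/\sigma}\,f_j(x)\big)_j,\qquad v_y=\big(\sqrt{\sigma_j/\sigma}\,g_j(y)\big)_j ,
\]
so that $W(x,y)=\sigma\ip{u_x}{v_y}$. Both $\rho(x)=2^{-2N}u_xu_x^T$ and $\rho'(y)=2^{-2N}v_yv_y^T$ are sources. They have the same sum, the diagonal matrix with entries $\sigma_j/\sigma$.

We bound their deficiencies. Since $\sum_j\sigma_j^2f_j(x)^2=\E_yW(x,y)^2\le1$, Cauchy--Schwarz gives $\|u_x\|^4\le\sigma^{-2}\sum_jf_j(x)^2$. Hence $\E\|u_x\|^4\le r/\eta$. Each $\rho(x)$ has rank at most one, so by concavity of the logarithm,
\[
D(x)\le\sum_x\tr\rho(x)\,\log\|u_x\|^2+\log r\le\log\E\|u_x\|^4+\log r\le\log(r^2/\eta)\le\Delta .
\]
In particular, $D(x^1)\le\Delta$ and $D(x^2\mid x^1)\le\Delta$. The same holds for $\rho'$.

Choose $i$ uniformly from $\{0,\dots,S-k-1\}$. Both $i$ and $i+k$ range over at least half of the indices. By Lemma~\ref{lem:facts}(d) and Remark~\ref{rem:cond}, each of the pairs
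\[
X=\big(h_{i+k}(x^1),\,h_i(x^2)\big),\qquad Y=\big(h_{i+k}(y^1)+\beta_{i+k},\ h_i(y^2)+\beta_i\big)
\]
has expected error at most $\frac28+\frac28=\frac12$ in its own source. Fix $i$ for which the two errors sum to at most one. For $z\in\Z_q^2$ put $P_z=\rho(X=z)$ and $P'_z=\rho'(Y=z)$. As the sources have the same sum, $\sum_z\|P_z-P'_z\|_1\le1$. Lemma~\ref{lem:matrix} and Cauchy--Schwarz now give
\[
\frac14\le\Big(\sum_z\big\|P_z^{1/2}(P'_z)^{1/2}\big\|_1\Big)^2\le rq^2\sum_z\tr(P_zP'_z)=\frac{rq^2}{\sigma^2}\,\E\big[W^2\,\one[X=Y]\big].
\]
Thus $q^2\E[W^2\one[X=Y]]\ge\eta/(4r)$.

When $X=Y$, test $i+k$ passes on the first copy and test $i$ passes on the second. In that case $\nu_k=q^2$ unless some further test passes. By \eqref{eq:overlap} and the independence of the copies, the exceptional inputs have probability at most $2\cdot\frac{3S}q\cdot\frac{3S^2}{2q^2}$. Discarding them loses at most $9S^3/q$.
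\end{proof}

\begin{theorem}\label{thm:reduction}
Suppose there is a $(\Delta,1/8)$-extractor on $N$ bits with $S$ forms, modulus $q$ and load at most $c$. Let $t\le S/2$ be large, and let $m,L,\theta$ be as above. Then the function $F$ in \eqref{eq:F} has $2t+4N$ inputs, is computed by a $\THR\circ\THR$ circuit of size $O((c+1)S)$, and satisfies
\[
\sr(F)\ge\frac{\min\{m,2^\Delta,q\}^{1/3}}{7S}.
\]
\end{theorem}
\begin{proof}
The argument of the sign in \eqref{eq:F} is an affine combination of $t$ two-input $\AND$s and at most $2S(2c+1)$ exact thresholds. This gives the circuit.

Let $r=\sr(F)$, with rows $(a,x)$ and columns $(b,y)$. Take the vectors of Theorem~\ref{thm:forster}, and define
\[
W_{a,b}(x,y)=\ip{u_{a,x}}{v_{b,y}},\qquad B(a,b)=\E_{x,y}W_{a,b}^2,\qquad A_k(a,b)=\E_{x,y}[\nu_kW_{a,b}].
\]
Then $\E B=1/r$. The matrix $B$ is bounded, because $B(a,b)$ is the inner product of $\E_xu_{a,x}u_{a,x}^T$ and $\E_yv_{b,y}v_{b,y}^T$. Each $A_k$ is a nonnegative combination of bounded matrices, of total weight at most $9S^2$. We estimate
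\[
\Sigma=\sum_{k=0}^{t-1}\E_{a,b}\big[A_k\cdot(\one[L=km]-\one[L=km-1])\big]
\]
in two ways. By \eqref{eq:smooth}, $\Sigma\le81tS^2/m^2$.

If $L(a,b)=km-1$, then $F=-1$ on the support of $\nu_k$, so $A_k(a,b)\le0$. If $L(a,b)=km$, then $F=1$ on that support, so $W_{a,b}\ge W_{a,b}^2$ there. In this case Lemma~\ref{lem:hit} gives $A_k(a,b)\ge B(a,b)/(4r)-\zeta$. Since $0\le L<tm$, applying \eqref{eq:equi} to $B$ and to the all-ones matrix yields
\[
\Sigma\ge\E\Big[\Big(\frac B{4r}-\zeta\Big)\one[m\text{ divides }L]\Big]\ge\frac1{4r}\Big(\frac1{rm}-\frac1{m^2}\Big)-\frac{2\zeta}m .
\]
Comparing the two estimates and multiplying by $m$,
\[
\frac1{4r^2}\le\frac{81tS^2+1}m+\frac{2r}{2^\Delta}+\frac{18S^3}q\le\frac{62\,rS^3}{\min\{m,2^\Delta,q\}} .
\]
The bound follows, as $4\cdot62<7^3$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
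Let $n_0$ be the largest power of two with $49n_0\le n$. Apply Theorem~\ref{thm:ext} to $n_0$ with $\epsilon=1/8$, and then Theorem~\ref{thm:reduction} with $t=n_0/2$. The resulting function has $49n_0$ inputs, which we pad to $n$ with dummy variables. Its circuit has size $O(S\log n)=n^{1+o(1)}$. Each of $m$, $2^\Delta$ and $q$ is $2^{\Omega(n)}$, and hence so is the sign rank. The circuit lower bounds follow from Lemma~\ref{lem:fklmss}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wires}]
Take $S=128t$ disjoint blocks of $t$ bits, and let $h_i$ be the binary value of block $i$. This is a linear form modulo $2^t$ of load less than one. By Lemma~\ref{lem:facts}(b,c), $\E_i\err(h_i)\le\sqrt{2D(x)/S}$, so these forms are a $(t,1/8)$-extractor. Theorem~\ref{thm:reduction} gives a function on $O(t^2)$ bits with sign rank $2^{\Omega(t)}$. Its circuit has $O(t)$ gates, each of fan-in $O(t)$. Choose $t=\Theta(\sqrt n)$ and pad.
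\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
Theorem~\ref{thm:wires} gives the lower bounds for gates and for wires. The matching upper bounds are Lemma~\ref{lem:upper} with $f=0$, $s'=s$, and with $f=s'=\lceil\sqrt w\,\rceil$. For the last claim, apply Theorem~\ref{thm:main} at an input length $n^{1-o(1)}$ for which the circuit has at most $n$ gates, and pad to $n$ inputs.
\end{proof}

\section{Conclusions}

Replacing the bottom weights of a polynomial size depth-2 threshold circuit by small ones can force the size up to $2^{\Theta(n)}$. The largest sign rank of such circuits is now known, up to the constant in the exponent, in terms of each of the three basic resources:
\[
2^{\Theta(n)}\ \text{for $n$ inputs},\qquad2^{\Theta(s)}\ \text{for $s$ gates},\qquad2^{\Theta(\sqrt w)}\ \text{for $w$ wires}.
\]

We have not obtained sign rank $2^{\Omega(n)}$ with strictly $O(n)$ gates. By Theorem~\ref{thm:reduction}, this would follow from a version of Theorem~\ref{thm:ext} with $O(n)$ forms of constant load. We also do not know whether a polynomially long decision list of exact thresholds can have sign rank $2^{\Omega(n)}$.

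\end{document}
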